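\documentclass{article}
\usepackage{amsmath,amssymb,a4}
\numberwithin{equation}{subsection}
\newcommand{\newsection}{\par\medskip\noindent\refstepcounter{subsection}{\large\bf\thesubsection\kern.3em}}
\newcommand{\head}[1]{\par\medskip\noindent{\large\bf #1:\kern.3em}}
\newcommand{\Proof}{\par\medskip\noindent\underline{Proof:}\kern1em}
\newcommand{\QED}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\FM}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\LARGE On the Gauss image of complete\\[1mm] constant mean curvature surfaces}

\vskip6mm
Claude. Autonomous unpublished manuscript
\end{center}

\section{Introduction}\refstepcounter{subsection}

The Gauss map of a surface of constant mean curvature $H$ in $\R^3$ is harmonic. The integrable systems constructions of such surfaces \cite{PS,Bo,DPW} produce this map first and recover the surface from it. In this way Dorfmeister and Haak \cite{DH} described the surfaces with periodic metric in the dressing orbit of the cylinder. They also stressed how difficult it is to read global geometry from the data of the construction. The present paper treats one of the basic global questions: how small can the image of the Gauss map of a complete surface be?

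For $H=0$ the image is a point or is dense, by Osserman \cite{Os}, and in the second case it omits at most four points, by Fujimoto \cite{Fu}. For $H\neq0$, Hoffman, Osserman and Schoen \cite{HOS} proved in 1982 that it lies in a closed hemisphere only for the round cylinder. The unduloids show that it can be an arbitrarily thin band about a great circle. This leads to two questions (see \cite{Se}, and compare the problem list \cite{Ya}).
\begin{description}
\item[(I)] Does the Gauss image always contain a great circle, as do Carmo conjectured?
\item[(II)] Except for the round cylinder, does it contain a neighbourhood of a great circle?
\end{description}

Seaman \cite{Se} confirmed do Carmo's conjecture for helicoidal surfaces. The usual way to show that a harmonic map cannot stay in a given region is to compose it with a convex function, as in \cite{JXY}. This cannot decide (I). Kendall \cite{Ke} found regions of $\Sp$ that contain no great circle and carry no strictly convex function, and Assimos and Jost \cite{AJ} constructed nonconstant harmonic maps of compact Riemann surfaces into them. Those maps are Gauss maps of complete \emph{branched} surfaces of constant mean curvature. A proof therefore has to use the absence of branch points.

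We prove (I) for the closure of the Gauss image, with no assumption on topology, embeddedness or area growth. We show that the answer to (II) is no, even for the closure and even for surfaces with doubly periodic metric.

\newsection\label{main}
We fix the terminology and state the results.

\head{Definition} A \emph{CMC-surface} is an immersion $\Psi:S\to\R^3$ of a connected surface without boundary, with constant mean curvature $H\ne0$. Its \emph{Gauss image} is the image $N(S)\subset\Sp$ of its unit normal.

\head{Theorem} {\em
1. The closure of the Gauss image of every complete CMC-surface contains a great circle.

2. There are complete, nonflat CMC-cylinders with doubly periodic metric whose Gauss image is compact and contains no neighbourhood of any great circle. The Gauss image can be taken arbitrarily close to the equator.

3. If the Gauss map of a complete CMC-surface omits neighbourhoods of two antipodal points, then the surface has no umbilics. Its universal cover is conformally $\mathbb C$, and its metric is given by a bounded solution of the $\sinh$-Gordon equation.}

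\medskip\noindent
The first part determines exactly for which closed sets a Bernstein theorem or a curvature estimate holds. We write $A$ for the shape operator, and $d(x)\in(0,\infty]$ for the supremum of the radii of compact intrinsic balls about $x$.

\head{Corollary} {\em For a closed set $C\subset\Sp$ the following are equivalent.
\begin{description}
\item[a)] $C$ contains no great circle.
\item[b)] No complete CMC-surface has its Gauss image in $C$.
\item[c)] There is a constant $c(C)$ such that $|A(x)|\le c(C)/d(x)$ on every surface of constant mean curvature, zero or not, with Gauss image in $C$.
\end{description}}

\head{Remark} For example, a complete CMC-surface cannot omit three caps of radius greater than $\pi/6$ centred at equally spaced points of the equator. We do not prove that the word ``closure'' can be removed from part 1; see Section~\ref{discussion}.

\medskip\noindent
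The proof of part 1 starts from Bonnet's decomposition $\Psi=X+N$, which writes a CMC-surface as the sum of a front $X$ of Gauss curvature $1$ and the unit sphere. In Section~2 we replace the unit sphere by another convex surface of Gauss curvature $1$, and show that branch points of the new sum are stable.

In Section~3 we assume that the closure of the Gauss image contains no great circle. We triangulate $\Sp$ with omitted vertices, and use Minkowski's problem to deform the unit sphere into a large polytope with rounded edges. No branch point can appear during this deformation.

In Section~4 we show that, in the limit, each part of the surface lying over a triangle becomes an entire graph. It follows that this part has at most three boundary curves. An asymptotic direction $v$ of one boundary curve can then be passed on from triangle to triangle, and the great circle $v^\perp$ gives a contradiction. Section~5 contains the proofs of parts 2 and 3.

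\section{Sums of fronts and convex surfaces}

This section contains the local computation behind the proof and the known results that we use.

\newsection\label{conv}
We scale a CMC-surface and choose the sign of $N$ so that
\begin{equation}
dN=A\,d\Psi,\qquad \operatorname{tr}A=1.
\end{equation}
Tangent planes are identified with $N^\perp$. We write $J=N\times{}$ for the rotation of $N^\perp$ by a right angle, and $j$ for the corresponding complex structure of $S$. Since $A$ is symmetric, $I-A=-JAJ$. The parallel front $X=\Psi-N$ therefore satisfies
\begin{equation}\label{dX}
dX=(I-A)\,d\Psi=-JAJ\,d\Psi.
\end{equation}
CMC-surfaces are real analytic, and each function $\ip Ne$, $e\in\R^3$, solves the Jacobi equation $\Delta\varphi+|A|^2\varphi=0$.

We use the similarity principle in the following form \cite{Be,HW}. If a smooth complex function on a disk satisfies $|f_{\bar z}|\le c|f|$, then either $f\equiv0$, or the zeroes of $f$ are isolated and have positive winding number.

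\newsection\label{compact}
For a closed set $C\ne\Sp$, let $\FM(C)$ be the class of complete CMC-surfaces, normalized as above, with $N(S)\subset C$.

\head{Lemma} {\em $|A|$ is uniformly bounded on $\FM(C)$. Let $S_k\in\FM(C)$ and $x_k\in S_k$, and translate so that $\Psi(x_k)=0$. Then a subsequence of $(S_k,x_k)$ converges, smoothly on intrinsic balls, to a pointed surface in $\FM(C)$.}

\Proof A bound on $|A|$ makes a surface a graph over disks of a fixed size. For constant mean curvature, elliptic estimates then bound all derivatives. Thus the second statement follows from the first.

For the first we use the standard rescaling argument. Suppose that $B_k$ are compact balls with centres $x_k$ and radii $r_k$, and that $r_k|A(x_k)|\to\infty$. Choose $y_k\in B_k$ maximizing $|A|\dist(\cdot,\partial B_k)$, and dilate by $|A(y_k)|$. A subsequence converges to a complete surface of constant mean curvature, with Gauss image in $C$ and with $|A|=1$ at the base point.

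If $|A|$ were unbounded on $\FM(C)$, we could take $r_k=1$. The dilation factors would tend to infinity, and the limit would be a complete nonflat minimal surface whose Gauss image is not dense. This contradicts \cite{Os}. \QED

\newsection\label{sum}
Let $U\subset\Sp$ be open. We call a smooth map $b:U\to\R^3$ \emph{admissible} if, at each $n\in U$, the differential $M=db_n$ is a symmetric positive definite endomorphism of $n^\perp$ with $\det M=1$. Thus $b$ parametrizes a surface of Gauss curvature $1$ by its normal. For a CMC-surface we consider
\begin{equation}
\Phi=X+b\circ N\qquad\text{on }N^{-1}(U).
\end{equation}
The choice $b(n)=n$ gives $\Phi=\Psi$.

\head{Lemma} {\em
a) At each point, $d\Phi$ is either zero or an isomorphism onto $N^\perp$.

b) On each component of $N^{-1}(U)$, either $\Phi$ is constant or the zeroes of $d\Phi$ are isolated.

c) Let $x$ be an isolated zero of $d\Phi$, and let admissible maps $b_k$ converge to $b$ in $C^1$ near $N(x)$. Then $d(X+b_k\circ N)$ has a zero for all large $k$.}

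\Proof We have $d\Phi=L\,d\Psi$ with $L=-JAJ+MA$. Since $M$ is symmetric with determinant $1$, we have $MJM=J$. Hence
\begin{equation}\label{intertwine}
LJ=JA+MAJ=(MJ)L,\qquad (MJ)^2=-I.
\end{equation}
The kernel of $L$ is therefore $J$-invariant, which proves a).

Fix $x$ and a basis $a_1,a_2$ of $N(x)^\perp$, and put $\Phi_i=\ip\Phi{a_i}$. Near $x$ the forms $\ip\cdot{a_i}$ are linear coordinates on $N^\perp$. If $(\alpha,\beta)$ is the first row of the matrix of $MJ$ in these coordinates, then \eqref{intertwine} gives
\[
d\Phi_1\circ j=\alpha\,d\Phi_1+\beta\,d\Phi_2 .
\]
The functions $\alpha,\beta$ are smooth, and $\beta\neq0$ because $MJ$ has no real eigenvalue. Solving for $d\Phi_2$ and taking the exterior derivative, we obtain $|\Delta\Phi_1|\le c|d\Phi_1|$.

So the similarity principle applies to $f=\partial_z\Phi_1$, where $z$ is a conformal coordinate. By a), the zeroes of $f$ are those of $d\Phi$. This proves b). A zero with nonzero winding number survives uniformly small perturbations of $f$, which proves c). \QED

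\newsection\label{facts}
Admissible maps will come from convex bodies. Let $B\subset\R^3$ be a convex body, with support function $h$ (homogeneous of degree one) and surface area measure $\mu_B$ on $\Sp$. Let $\sigma$ be the area measure of $\Sp$.

For $c\in\Sp$, consider the convex function $u(y)=h(c+y)$ on $c^\perp$. Its Monge--Amp\`ere measure assigns to a set the area of the set of subgradients at its points. This measure is the image of $\ip nc\,d\mu_B(n)$ under central projection of the open hemisphere about $c$. In particular, on an open set where $\mu_B=\sigma$,
\begin{equation}\label{MA}
\det D^2u=(1+|y|^2)^{-2}
\end{equation}
in the sense of Alexandrov. The integral of the right hand side over the plane is $\pi$.

We quote three results; see \cite[Chapter 8]{Sch} for the first and \cite{He,Fi} for the others.
\begin{description}
\item[(i)] A finite measure on $\Sp$ with barycentre $0$, not concentrated on a great circle, is $\mu_B$ for a convex body $B$, unique up to translation. Up to translation, $B$ depends continuously on the measure, for the weak topology and the Hausdorff distance.
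\item[(ii)] On a domain in the \emph{plane}, Alexandrov solutions of $\det D^2u=\psi$ with smooth $\psi>0$ are smooth. For fixed $\psi$, locally uniform convergence of solutions implies locally smooth convergence.
\item[(iii)] On a bounded convex domain, with $\psi\geq0$ bounded, there is a unique convex solution which is continuous up to the boundary and vanishes there. Two convex solutions that are continuous up to the boundary, and ordered on it, are ordered everywhere.
\end{description}
By (ii), $b=\nabla h$ is admissible on every open set on which $\mu_B=\sigma$.

\section{From the sphere to a polytope}

Until the end of Section~\ref{end} we assume that $C\subset\Sp$ is closed and contains no great circle, and that there exists a surface $S_0\in\FM(C)$. Part 1 of Theorem~\ref{main} says that this is impossible.

\newsection\label{triang}
We begin with a triangulation adapted to $C$. Triangles are closed, and $T^\circ$ denotes the interior of $T$.

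\head{Lemma} {\em There are points $p_1,\dots,p_m\in\Sp\setminus C$ with the following properties.
\begin{description}
\item[a)] Their convex hull contains $0$ in its interior and has only triangular faces. Central projection of the faces thus gives a geodesic triangulation of $\Sp$.
\item[b)] Every great circle has a point $q$ such that all triangles containing $q$ are disjoint from $C$.
\item[c)] For every side $p_ip_j$, zero is a regular value of $\ip N{p_i\times p_j}$ on $S_0$.
\end{description}}

\Proof Every great circle meets the open set $\Sp\setminus C$. Since the space of great circles is compact, some compact set $\Omega\subset\Sp\setminus C$ meets all of them. Choose $0<\varepsilon<\frac13\dist(\Omega,C)$.

Call an open disk of radius $\varepsilon$ a \emph{test disk} if its closure meets $\Omega$. Test disks are disjoint from $C$, and their centres form a compact set. So we can choose finitely many points $p_i\notin C$ such that each test disk contains one of them, and this remains true after small perturbations of the $p_i$. Every open hemisphere contains a test disk, so $0$ is interior to the convex hull.

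By Sard's theorem, zero is a regular value of $\ip Ne$ on $S_0$ for almost all $e$. A small perturbation therefore achieves c), and also that no four of the points are coplanar. This gives a).

The plane of a face cuts off a closed cap which contains the corresponding triangle and has no $p_i$ in its interior. If the triangle contains a point $q\in\Omega$, the radius of this cap is less than $\varepsilon$, since otherwise it would contain a test disk. The triangle is then disjoint from $C$, which proves b). \QED

The polar polytope
\[
P=\{x\in\R^3:\ip x{p_i}\le1,\ i=1,\dots,m\}
\]
has facet normals $p_i$. The normal cones of its vertices are the cones over the triangles, and those of its edges are the cones over the sides.

\newsection\label{deform}
For $t\ge0$ let $B_t$ be the convex body with surface area measure $\sigma+t\mu_P$. Bodies of this kind, bounded by a surface of curvature $1$ and finitely many flat faces, were studied by Alarc\'on and Souam \cite{AS}. Up to translations, $B_0$ is the unit ball and
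\begin{equation}\label{toP}
t^{-1/2}B_t\longrightarrow P\qquad(t\to\infty).
\end{equation}
Let $h_t$ be the support function of $B_t$. The map $b_t=\nabla h_t$ is admissible on $\Sp\setminus\{p_1,\dots,p_m\}$. By (i) and (ii), $M_t=db_t$ is continuous on $[0,\infty)\times C$.

\head{Proposition} {\em For all $t\ge0$ and all $S\in\FM(C)$, the map $\Phi_t=X+b_t\circ N$ is an immersion of $S$.}

\Proof First, $\Phi_t$ is not constant. Otherwise $I-A+M_tA=0$, so that $A^{-1}=I-M_t$ is bounded. Then $N$ is a local diffeomorphism which shrinks lengths at most by a fixed factor. As $S$ is complete, $N$ is a covering of $\Sp$, contrary to $C\neq\Sp$.

Let $\mathcal T$ be the set of $t\geq0$ for which $d\Phi_t$ has a zero on \emph{some} surface of $\FM(C)$. It is closed by Lemma~\ref{compact}, applied with the zeroes as base points. It is open by Lemma~\ref{sum} b) and c). It does not contain $0$, because $d\Phi_0=d\Psi$. Hence $\mathcal T$ is empty, and Lemma~\ref{sum} a) finishes the proof. \QED

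This is the step which fails for branched surfaces.

\newsection\label{limit}
Fix a triangle $T$, and number the points so that its vertices are $p_1,p_2,p_3$. Translate $B_t$ so that
\[
h_t(p_1)=h_t(p_2)=h_t(p_3)=0 .
\]
By \eqref{toP}, $t^{-1/2}B_t$ then converges to the translate $P_T$ of $P$ which has the vertex belonging to $T$ at the origin. On the standard triangle $\triangle=\{x,y\ge0,\ x+y\le1\}$ put
\[
v_t(x,y)=h_t\big((1-x-y)p_1+xp_2+yp_3\big).
\]
After an affine change of variables, \eqref{MA} reads $\det D^2v_t=\psi$ in the interior of $\triangle$. Here $\psi$ is smooth and positive on $\triangle$ and does not depend on $t$.

Let $v_T$ be the convex solution of this equation with zero boundary values. Let $h_T$ be the corresponding homogeneous convex function on the cone over $T$. Then $b_T=\nabla h_T$ is admissible on $T^\circ$.

\head{Lemma} {\em As $t\to\infty$, $b_t\to b_T$ locally smoothly on $T^\circ$.}

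\Proof By (ii) and (iii), it suffices to show that $v_t\to0$ uniformly on $\partial\triangle$. Consider the side $p_1p_2$. Let $n_0$ be its midpoint and $e$ a unit vector orthogonal to $p_1,p_2$. We use orthonormal coordinates $(y_1,y_2)$ on $n_0^\perp$ with second axis $\R e$, and put $u_t(y)=h_t(n_0+y)$.

The side becomes a segment $[-a,a]\times\{0\}$, with $u_t(\pm a,0)=0$. Put $\eta_t=-u_t(0,0)$. Convexity gives $-2\eta_t\le u_t\le0$ on the segment, and the convergence to $P_T$ gives $\eta_t=o(\sqrt t)$. We must show that $\eta_t\to0$.

The edge of $P_T$ belonging to our side lies on $\R e$. Let $E$ be its closed middle third, and consider the rectangle
\[
R_t=\{(\xi_1,\xi_2):\ |\xi_1|<\eta_t/a,\ \ \xi_2e\in\sqrt t\,E\}.
\]
Let $V\subset n_0^\perp$ be a compact neighbourhood of the segment which contains no vertex of the triangulation except $p_1,p_2$. For $\zeta\in E$, the function $h_{P_T}(n_0+y)-\ip\zeta y$ vanishes on the segment and is positive elsewhere.

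For large $t$ and all $\xi\in R_t$, the function $t^{-1/2}(u_t(y)-\ip\xi y)$ is uniformly close on $V$ to one of these functions. It therefore has a minimum in the interior of $V$, and $\xi$ is a subgradient of $u_t$ at that point. The point is not $(\pm a,0)$, because subgradients there satisfy $\pm\xi_1\ge\eta_t/a$.

Thus $R_t$ consists of subgradients at points where \eqref{MA} holds, and its area is at most $\pi$. This gives $\eta_t=O(t^{-1/2})$. \QED

\newsection\label{cusp}
The surface $b_T$ runs to infinity along three half-lines. In precise terms:

\head{Lemma} {\em Let $n_k\in T^\circ$ converge to an interior point of the side $p_1p_2$. Then
\[
\ip{b_T(n_k)}{p_1}\to0,\qquad \ip{b_T(n_k)}{p_2}\to0,\qquad \ip{b_T(n_k)}{p_3}\to-\infty .
\]}

\Proof By convexity,
\begin{equation}\label{support}
\ip{b_T(n_k)}p\le h_T(p)\qquad\text{for all $p$ in the cone over $T$}.
\end{equation}
So the three numbers in the statement are nonpositive. If $n_k=\sum\lambda_ip_i$, then $\sum\lambda_i\ip{b_T(n_k)}{p_i}=h_T(n_k)\to0$. Since $\lambda_1$ and $\lambda_2$ stay away from zero, the first two limits follow.

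Suppose that $\ip{b_T(n_k)}{p_3}\ge-L$ along a subsequence, with $L>0$. In the limit, \eqref{support} gives $-Ly\le v\le0$ on $\triangle$, where $v=v_T$. For $x\in[\frac14,\frac12]$ and $0<y\le\frac18$, convexity then gives $|v_x|\le4Ly$ and $v_y\ge-L$. From $v_{xx}v_{yy}\ge\min\psi>0$ and the Cauchy--Schwarz inequality we obtain
\[
\frac{\min\psi}{16}\le\int_{1/4}^{1/2}v_{xx}\,dx\int_{1/4}^{1/2}v_{yy}\,dx\le 8Ly\int_{1/4}^{1/2}v_{yy}\,dx .
\]
Hence the integral of $v_{yy}$ over $[\frac14,\frac12]\times(0,\frac18]$ is infinite. This contradicts $v_y\ge-L$. \QED

\section{Great circles}

We now cut the surfaces along the preimages of the sides. Since the vertices are not in $C$, the Gauss map meets each side only in a fixed compact subset of its interior. By a \emph{continuum} we mean a compact connected set with more than one point.

\newsection\label{mono}
The front $X$ moves monotonically along the cuts.

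\head{Lemma} {\em Let $S\in\FM(C)$.

a) For $e\ne0$, the function $\ip Ne$ does not vanish on any nonempty open set. Every continuum in its zero set contains an arc of regular zeroes.

b) Let $p_1p_2$ be a side, and let $e$ be a unit vector orthogonal to $p_1,p_2$. Along an arc of regular zeroes of $\ip Ne$ that is mapped by $N$ into this side, one of the functions $\ip X{p_1}$, $\ip X{p_2}$ is strictly increasing and the other is strictly decreasing.

c) Neither of these two functions is constant on a continuum that is mapped by $N$ into the side.}

\Proof a) If $\ip Ne$ vanishes on an open set, it vanishes identically. By \cite{HOS} the surface is then a round cylinder, so $C$ contains a great circle. Thus $\ip Ne$ is a nontrivial solution of the Jacobi equation, and its singular zeroes are isolated \cite{HW}. The second claim follows.

b) Along the arc, $e$ is tangent to the surface, and the gradient of $\ip Ne$ is $Ae\ne0$. So $\tau=JAe$ is tangent to the arc, and $dX(\tau)=JA^2e$ by \eqref{dX}. The tangential part of $p_i$ is $\ip{p_i}{Je}Je$. Therefore
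\[
\ip{dX(\tau)}{p_i}=\ip{p_i}{Je}\,|Ae|^2,\qquad i=1,2 .
\]
The vector $Je$ is tangent to the side at $N$, the point $N$ lies strictly between $p_1$ and $p_2$, and the side is shorter than $\pi$. Hence $\ip{p_1}{Je}$ and $\ip{p_2}{Je}$ are nonzero and have opposite signs.

c) follows from a) and b). \QED

\newsection\label{graph}
The next result is the main step. Let $T$ be a triangle with vertices $p_1,p_2,p_3$. Let $c$ be the unit normal of the plane through these points, with $\ip c{p_i}>0$. Then $\ip nc$ has a positive lower bound on $T$.

\head{Theorem} {\em Let $S\in\FM(C)$, and let $D$ be a component of $N^{-1}(T^\circ)$. Then $\Phi_T=X+b_T\circ N$ embeds $D$ as an entire graph over $c^\perp$.}

\Proof \emph{$\Phi_T$ is an immersion.} By \cite{HOS}, $D\ne S$, so $D$ has a boundary point. By Lemma~\ref{cusp}, $\Phi_T$ is unbounded near that point. It is therefore not constant, and the zeroes of $d\Phi_T$ are isolated. By Lemma~\ref{sum} c) and Lemma~\ref{limit}, such a zero would produce a zero of $d\Phi_t$ for large $t$. This is excluded by Proposition~\ref{deform}.

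\emph{The induced metric is complete.} Let $\gamma:[0,1)\to D$ be a path such that $\Phi_T\circ\gamma$ has finite length. We must show that $\gamma$ converges in $D$.

Suppose that $\gamma$ does not converge in $S$. Then there are $\varepsilon>0$ and subarcs $\gamma_k$, with parameters tending to $1$, each of which runs inside an intrinsic ball of radius $\varepsilon$ from its centre $x_k$ to its boundary. The diameters of $\Phi_T(\gamma_k)$ tend to zero. By Lemma~\ref{compact} we may assume that $(S,x_k)$ converges to a pointed surface $S'\in\FM(C)$, and that the arcs $\gamma_k$ converge in the Hausdorff sense to a continuum $\Lambda\subset S'$. We have $N(\Lambda)\subset T$. There are two cases.
\begin{itemize}
\item Some $y\in\Lambda$ has $N(y)\in T^\circ$. Near $y$ the translated maps $\Phi_T$ converge uniformly to the map $\Phi_T$ of $S'$, which is therefore constant on $\Lambda$ near $y$. By the first step, applied to $S'$, this map is injective near $y$. So $y$ is isolated in $\Lambda$, which is impossible.
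\item $N(\Lambda)\subset\partial T$. As $N(\Lambda)$ is connected and contains no vertex, it lies in the interior of one side, say $p_1p_2$. By Lemma~\ref{cusp}, $\ip{b_T\circ N}{p_1}\to0$ uniformly on $\gamma_k$. Hence $\ip X{p_1}$ is constant on $\Lambda$, contrary to Lemma~\ref{mono} c).
\end{itemize}
So $\gamma$ converges in $S$. The limit is not in $\partial D$, since $|\Phi_T|\to\infty$ there by Lemma~\ref{cusp}.

\emph{Conclusion.} The normal of $\Phi_T$ is $N$, and $\ip Nc$ is bounded below on $D$. The projection of $\Phi_T$ to $c^\perp$ is thus a local diffeomorphism which shrinks lengths of a complete metric at most by a fixed factor. It is a covering of the plane, hence a diffeomorphism. \QED

\newsection\label{lines}
From now on we work on $S_0$. By Lemma~\ref{triang} c), the preimage of a side is a closed one-dimensional submanifold of $S_0$. We call its components the \emph{lines} over that side. By Lemma~\ref{mono} b), no line is a closed curve, so each is a properly embedded copy of $\R$.

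A line borders exactly one component of $N^{-1}(T^\circ)$ for each of the two triangles $T$ adjacent to its side. The boundary of each such component is a union of lines.

A unit vector $v$ is an \emph{asymptotic direction} of a line $\Gamma$ if $X(x_k)/|X(x_k)|\to v$ for some sequence $x_k\in\Gamma$ which leaves every compact set.

\head{Lemma} {\em There is $\eta>0$ such that, for every line $\Gamma$ over a side $p_1p_2$,
\begin{equation}\label{linear}
|\ip{X(y)-X(x)}{p_i}|\ge\eta\,(\dist(x,y)-1),\qquad x,y\in\Gamma,\quad i=1,2.
\end{equation}
Every such line has an asymptotic direction, and each of its asymptotic directions $v$ satisfies
\begin{equation}\label{signs}
\ip v{p_1}\ip v{p_2}<0 .
\end{equation}}

\Proof We claim that $\ip X{p_i}$ changes by at least some $\eta>0$ along every arc of a line whose endpoints have distance at least $1$. If not, monotonicity gives arcs running from the centre to the boundary of a unit ball on which the oscillation of $\ip X{p_i}$ tends to zero. By Lemma~\ref{compact}, a subsequence converges to a continuum which violates Lemma~\ref{mono} c).

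Subdividing the arc from $x$ to $y$ and using monotonicity again, we obtain \eqref{linear}. In particular $|X|\to\infty$ along $\Gamma$, so asymptotic directions exist. The two scalar products in \eqref{linear} have opposite signs, and $|X(y)-X(x)|\le\dist(x,y)+2$. This gives \eqref{signs}. \QED

\newsection\label{three}
Theorem~\ref{graph} limits the number of lines around a component.

\head{Proposition} {\em The boundary of a component $D$ of $N^{-1}(T^\circ)$ contains at most one line over each side of $T$.}

\Proof The vectors $p_1-p_2$ and $p_3-p_1$ span $c^\perp$. By Theorem~\ref{graph}, the map
\[
G=(G_1,G_2)=\big(\ip{\Phi_T}{p_1-p_2},\ \ip{\Phi_T}{p_3-p_1}\big):D\to\R^2
\]
is injective. Let $\Gamma\subset\partial D$ be a line over $p_1p_2$. By Lemma~\ref{cusp}, $G_2$ tends to $-\infty$ at $\Gamma$, while $G_1$ extends continuously to $\Gamma$ with values $\ip X{p_1-p_2}$. By Lemma~\ref{mono} b) and \eqref{linear}, these values run monotonically through all of $\R$.

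Near the zero of $G_1$ on $\Gamma$, choose a small rectangle $W\cong[-1,1]\times[0,1]$ in $D\cup\Gamma$ which meets $\Gamma$ in its bottom side. We can arrange that $G_1<0$ on its left side and $G_1>0$ on its right side. For every large $r$, we have $G_2>-r$ on the top side, and $G_2<-r$ on a horizontal segment close to the bottom. By the Poincar\'e--Miranda theorem, $G$ takes the value $(0,-r)$ in $W\cap D$.

Two different lines over $p_1p_2$ would give two disjoint rectangles of this kind. This contradicts the injectivity of $G$. \QED

\newsection\label{near}
Next we show that each line is accompanied by a second one.

\head{Lemma} {\em There is $R>0$ with the following property. If $D$ is a component of $N^{-1}(T^\circ)$ and $\Gamma\subset\partial D$ is a line, then every point of $\Gamma$ is within distance $R$ of another line in $\partial D$.}

\Proof Otherwise there are components $D_k$, lines $\Gamma_k\subset\partial D_k$ and points $x_k\in\Gamma_k$ with
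\begin{equation}\label{only}
\partial D_k\cap B(x_k,k)\subset\Gamma_k ,
\end{equation}
where $B(x,r)$ is the closed intrinsic ball. We may assume that $T$ and the side $p_1p_2$ do not depend on $k$. Let $e$ be the unit vector orthogonal to $p_1,p_2$ with $\ip e{p_3}>0$, and put
\[
\rho=\frac{\ip Ne}{\ip Nc}.
\]
This function is uniformly bounded on $\overline{D_k}$, positive on $D_k$ and zero on $\Gamma_k$. As a quotient of Jacobi functions, it satisfies $\operatorname{div}(\ip Nc^2\nabla\rho)=0$. Let $m_k(r)$ be its maximum on $\overline{D_k}\cap B(x_k,r)$.

Pass to a limit of $(S_0,x_k)$. Arcs of $\Gamma_k$ from $x_k$ to the boundary of $B(x_k,1)$ subconverge to a continuum, and by Lemma~\ref{mono} a) this continuum contains a regular zero of $\ip Ne$. In a fixed small neighbourhood of that zero, and for large $k$, the zero set is an arc of $\Gamma_k$, and the set $\{\ip Ne>0\}$ lies in $D_k$. Hence $m_k(2)\ge s$ along a subsequence, for some $s>0$.

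The functions $m_k$ are nondecreasing and uniformly bounded. So there are $r_k\in[2,k-1]$ with $m_k(r_k+1)-m_k(r_k)\to0$. Let $z_k$ be a point where $m_k(r_k)$ is attained. Since $\rho(z_k)\ge s$ and $|dN|$ is bounded, \eqref{only} shows that $D_k$ contains a ball of fixed radius, at most $1$, about $z_k$. On this ball $\rho\le\rho(z_k)+o(1)$.

On a limit of $(S_0,z_k)$, the function $\rho$ therefore has a local maximum $\rho_0$. By the strong maximum principle, $\ip N{e-\rho_0c}$ vanishes on an open set. As $e$ and $c$ are linearly independent, this contradicts Lemma~\ref{mono} a). \QED

\newsection\label{end}
We can now prove part 1 of Theorem~\ref{main}.

\Proof The Gauss image of $S_0$ is not contained in the interior of one triangle, so there is a line. Let $v$ be one of its asymptotic directions. Call a side \emph{marked} if some line over it has the asymptotic direction $v$. By \eqref{signs}, the great circle $v^\perp$ strictly separates the endpoints of every marked side.

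We claim that a triangle $T$ with one marked side has a second one. Let $\Gamma$ be a line over the marked side, with a divergent sequence $x_k\in\Gamma$ such that $X(x_k)/|X(x_k)|\to v$. Let $D$ be the component of $N^{-1}(T^\circ)$ which borders $\Gamma$. By Lemma~\ref{near}, there are points $x_k'\in\partial D\setminus\Gamma$ with $\dist(x_k,x_k')\le R$.

By Proposition~\ref{three}, $\partial D\setminus\Gamma$ consists of at most two lines, and they lie over the other sides of $T$. One of them contains infinitely many $x_k'$. Since $X(x_k')-X(x_k)$ is bounded, this line has the asymptotic direction $v$. This proves the claim.

Thus $v^\perp$ meets each triangle with a marked side in an arc joining interior points of two marked sides. At both ends this arc continues into another triangle with a marked side. The union of these arcs is nonempty, open and closed in $v^\perp$, so it is all of $v^\perp$.

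A marked side carries a line and therefore meets $C$. So every point of $v^\perp$ lies in a triangle which meets $C$. This contradicts Lemma~\ref{triang} b). \QED

\newsection
It remains to prove Corollary~\ref{main}.

\Proof Condition c) implies b), because a complete CMC-surface has $d=\infty$ and $A\ne0$. Condition b) implies a), because every great circle is the Gauss image of a round cylinder.

Suppose that a) holds and c) fails. The rescaling in the proof of Lemma~\ref{compact} then gives a complete surface of constant mean curvature, not a plane, with Gauss image in $C$. If its mean curvature is zero, this contradicts \cite{Os}. Otherwise it contradicts part 1 of Theorem~\ref{main}. \QED

\section{Gauss images in a band}

In this section the Gauss map avoids the poles, and we write
\[
N=(\cos u\cos\theta,\ \cos u\sin\theta,\ \sin u).
\]
In a conformal coordinate, $N$ is harmonic if and only if
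\[
\Delta u+\sin u\cos u\,|\nabla\theta|^2=0,\qquad \Delta\theta=2\tan u\,\ip{\nabla u}{\nabla\theta}.
\]

\newsection\label{example}
We prove part 2 of Theorem~\ref{main} by bifurcation from the doubly covered round cylinder. A symmetry will force the Gauss image to be pinched to a point on one meridian.

\Proof We use the conformal coordinate $x+iy/\sqrt\tau$, with a parameter $\tau>0$, and put $\theta=x+\phi$. The harmonic map equations become
\begin{equation}\label{system}
\begin{aligned}
u_{xx}+\tau u_{yy}+\sin u\cos u\,\big((1+\phi_x)^2+\tau\phi_y^2\big)&=0,\\
\phi_{xx}+\tau\phi_{yy}-2\tan u\,\big(u_x(1+\phi_x)+\tau u_y\phi_y\big)&=0 .
\end{aligned}
\end{equation}
Consider pairs $(u,\phi)$ of functions on $\R^2$ which are odd and $4\pi$-periodic in $x$, even in $y$, and satisfy
\[
u(x,y+\pi)=-u(x,y),\qquad\phi(x,y+\pi)=\phi(x,y).
\]
The left hand side of \eqref{system} is a smooth map from small $C^{2,\alpha}$ pairs with these symmetries to $C^{0,\alpha}$ pairs with the same symmetries. It vanishes at $(0,0)$ for every $\tau$, and its linearization there is Fredholm of index zero.

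The Fourier modes are $\sin(lx/2)\cos(ky)$ with $l\ge1$, where $k$ is odd for $u$ and even for $\phi$. The linearization multiplies them by
\[
1-\tfrac14l^2-\tau k^2\quad\text{(for $u$)},\qquad -\tfrac14l^2-\tau k^2\quad\text{(for $\phi$)}.
\]
At $\tau=\frac34$ the kernel is spanned by the single $u$-mode $l=k=1$, and the eigenvalue of this mode has nonzero derivative in $\tau$. These are the hypotheses of the theorem of Crandall and Rabinowitz \cite{CR}. For small $\varepsilon>0$ it gives solutions with
\[
\tau=\tfrac34+o(1),\qquad u=\varepsilon\sin(x/2)\cos y+o(\varepsilon),\qquad\phi=o(\varepsilon)\qquad\text{in }C^{2,\alpha}.
\]
They are smooth by elliptic regularity.

Since $N$ is harmonic, the form $dN-N\times(dN\circ j)$ is closed. Let $\Psi$ be a primitive. Then $d\Psi\circ j=J\,d\Psi$, and
\[
\Psi_x=N_x-\sqrt\tau\,N\times N_y
\]
has length $1+O(\varepsilon)$. So $\Psi$ is a conformal immersion with normal $N$. Its defining equation says that $I=A-JAJ$, that is, $\operatorname{tr}A=1$. The metric is doubly periodic, hence complete.

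On $y=0$ we have $N_y=0$. So $\Psi$ is $4\pi$-periodic in $x$ and descends to a cylinder. It is not flat, because $\theta_xu_y-\theta_yu_x=-\varepsilon+o(\varepsilon)$ at $(\pi,\pi/2)$.

The Gauss image is compact and lies within $O(\varepsilon)$ of the equator. By the symmetries, $u=\phi=0$ on the lines $x\in2\pi\Z$. Since $\theta_x>0$, these lines are exactly the set where $\theta\in2\pi\Z$. Thus the Gauss image meets the closed meridian $\theta=0$ only in the point $(1,0,0)$, and its interior does not meet this meridian at all. Every great circle meets the closed meridian. Hence no great circle lies in the interior of the Gauss image. \QED

\head{Remark} Doubly periodic metrics close to that of the cylinder are familiar from the work on Wente's tori \cite{We,Ab}. We do not claim that these surfaces are new; what matters here is the shape of their Gauss image.

\newsection\label{band}
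We prove part 3 of Theorem~\ref{main}. Let $C$ be a band $|u|\le u_0<\pi/2$.

\Proof A surface in $\FM(C)$ is not a round sphere. Its umbilics are therefore isolated, and the principal line fields have negative index at them. Away from umbilics, let $k_1<k_2$ be the principal curvatures, with unit directions $e_1,e_2$, and define $w$ by $k_2-k_1=e^{-2w}$. There are local coordinates $z=x+iy$ in which
\[
ds^2=e^{2w}|dz|^2,\quad N_x=\sinh w\;e_1,\quad N_y=\cosh w\;e_2,\quad\Delta w+\sinh w\cosh w=0 .
\]
By Lemma~\ref{compact}, $w$ is bounded below on $\FM(C)$. It tends to $+\infty$ at umbilics.

Let $\beta$ be the angle from the eastward direction at $N$ to $e_1$. Then
\begin{equation}\label{angles}
u_x=\sinh w\sin\beta,\quad\cos u\;\theta_x=\sinh w\cos\beta,\quad\cos u\;\theta_y=\pm\cosh w\sin\beta .
\end{equation}
In particular $|u_x|\le|\theta_y|$, so locally $|\Delta\theta|\le c|\theta_y|$. The function $\chi=\theta_x-i\theta_y$ therefore satisfies
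\begin{equation}\label{chi}
|\chi_{\bar z}|\le c\,|\chi-r|\qquad\text{for every real }r .
\end{equation}

Let $Z$ be the set of nonumbilic points with $\sin\beta=0$. Equivalently, $\chi$ is real at these points. Suppose that $Z$ is nonempty for some surface in $\FM(C)$. Let $r$ be the infimum of $F=\sinh w/\cos u$ over the sets $Z$ of all surfaces in $\FM(C)$. It is finite, and $w$ is bounded along a minimizing sequence. By Lemma~\ref{compact}, it is attained at a point $x_0\in Z$ of some $S\in\FM(C)$.

Replacing $z$ by $-z$ if necessary, we have $\cos\beta>0$ near $x_0$. By \eqref{angles}, $\chi=F$ on $Z$ near $x_0$. If $\chi-r$ had an isolated zero at $x_0$, its winding number would be positive by \eqref{chi}. Then $\chi$ would take real values less than $r$ near $x_0$, contrary to the choice of $r$. Hence $\chi\equiv r$ near $x_0$.

By analyticity, $\sin\beta=0$ and $F=r$ at all nonumbilic points of $S$. So $w$ is bounded and $S$ has no umbilics. Along a complete integral curve of $e_2$, the latitude $u$ then changes monotonically at the rate $k_2\ge\frac12$. This is impossible.

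Thus $Z$ is always empty: $e_1$ is never parallel to the eastward direction. The line field $e_1$ would then have index zero at an umbilic, so no surface in $\FM(C)$ has umbilics. By Lemma~\ref{compact}, $w$ is also bounded above. The flat metric $e^{-2w}ds^2$ is therefore complete, and $z$ identifies the universal cover with $\mathbb C$. \QED

\head{Remark} Suppose in addition that the metric has a period $q\ne0$. The Jacobi functions of Pinkall and Sterling \cite{PS} are polynomials in the derivatives of $w$. They are therefore bounded solutions of $\Delta\varphi+\cosh(2w)\varphi=0$ on the flat cylinder $\mathbb C/q\Z$. For a bounded potential such solutions form a finite dimensional space \cite{CDM}, so the surface is of finite type. This argument is taken from \cite{HKS}. In \cite{DH}, finite type is proved for periodic metrics in the dressing orbit of the cylinder. Here a condition on the Gauss image replaces the dressing hypothesis.

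\newsection\label{discussion}
We close with a comparison of methods and with what remains open.

Counting second order contacts with a family of model surfaces by an index is a classical idea of Hopf and Alexandrov; see G\'alvez and Mira \cite{GM} for a modern version. Comparison with a model that becomes infinite along the sides of a polygon goes back to the use of Scherk's surface by Finn and Osserman \cite{FO}. In our situation the surface need not be compact or parabolic, and no index sum is available. We use only the stability of contacts, applied to the whole compact class $\FM(C)$ at once.

Part 1 of Theorem~\ref{main} settles do Carmo's conjecture as literally stated whenever the Gauss image is closed. In general it leaves open whether the omitted set could meet every great circle although its interior does not. Our proof needs the vertices $p_i$ to be omitted together with a neighbourhood, both in Proposition~\ref{deform} and in the estimate \eqref{linear}. We expect that this restriction can be removed.

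\end{document}
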